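# The $p$-canonical basis of affine $A_2$ and the Lusztig–Williamson billiards conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a formula for the $p$-canonical basis of the Hecke algebra of type $\tilde A_2$, valid in every characteristic, in terms of minimal tilting complexes of line bundle cohomology. We use it to prove the billiards conjecture of Lusztig and Williamson on tilting modules for $SL_3$, as corrected by L. T. Jensen.

## 1. Introduction

Libedinsky and Patimo [LP] described the indecomposable objects of the Hecke category of type $\tilde A_2$ in characteristic zero. They named the case of characteristic $p$, and the billiards conjecture, as the real goal.

The antispherical $p$-canonical basis gives the characters of tilting modules for $SL_3$ [EL, RW]. Donkin's tensor product formula [Do] reduces these to the alcoves along a wall of the dominant chamber. For general $p$, those characters were known only for weights up to about $2p^2$ [JG, Pa].

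From computer calculations for $p=3,5,7$, Lusztig and Williamson [LW] defined elements $\zeta_n$ by a discrete dynamical system, which L. T. Jensen [JT] later corrected. The conjecture has two parts. First, $\zeta_n$ is the $p$-canonical basis element for $n<2p(p+1)$. Second, $\zeta_n$ is the "second generation" element for all $n$. Elias and Hazi [EH] recently made the second part precise, using the $q$-deformed Hecke category at a root of unity, and proved lower bounds supporting it. We prove both parts.

**Notation.** Weights $\lambda=(\lambda_1,\lambda_2)$ are written in fundamental weights. Labels of modules are shifted by $\rho$: for $\mu_1,\mu_2\ge1$, the character $\chi_\mu$ and the modules $\Delta(\mu),\nabla(\mu),T(\mu)$ have highest weight $\mu-\rho$.

Fix an algebraically closed field $\Bbbk$ and $q\in\Bbbk^\times$. Let $O=\Bbbk[\xi_1,\xi_2,\xi_3]$ and set $\xi_{i+3}=q^2\xi_i$. The simple reflection $s_i$, for $i\in\mathbb Z/3$, swaps $\xi_i,\xi_{i+1}$ and fixes $\xi_{i+2}$. Let $\tilde C_w$ be the canonical basis of the resulting Hecke category, and $C_w$ the Kazhdan–Lusztig basis. Their images in the antispherical module are $\tilde N_w$ and $N_w$. For $q=1$ in characteristic $p$, the $\tilde C_w$ form the $p$-canonical basis. For $q$ a complex root of unity, they form the exotic basis of [EH].

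Let $x_n=s_0s_1s_2s_0\cdots$ have length $n$. We label the reflections so that these alcoves run along the wall $\lambda_2=0$. For strictly dominant $\mu$ and a simple reflection $s$, exactly one of the two alcoves in $\mu+[0,1]^2$ has $s$ as a right descent. Write $N_{\mu,s}$ for its basis element. Put $\varphi_0=1$ and $\varphi_b=v^b+v^{-b}$ for $b>0$.

Let $U$ be Lusztig's quantum group for $\mathfrak{sl}_3$ at $(\Bbbk,q)$, or the group $SL_3$ if $q=1$. Let $\mathcal T$ be its category of tilting modules. Every $X\in D^b(\operatorname{Rep}U)\cong K^b(\mathcal T)$ has a unique minimal complex $X^\bullet$ of tilting modules. Let $J(\lambda)=R\mathrm{Ind}(\lambda-\rho)$ be derived induction from the negative Borel. Define
$$z_d(X)=\sum_{r\ge d}(-1)^{r-d}\operatorname{ch}X^{-r},\qquad H_{a,b}=J(-a,a+b)[1],\qquad z_{a,b}=z_b(H_{a,b}).$$

**Theorem A.** *For every $(\Bbbk,q)$ and $n\ge1$, with $s$ the last letter of $x_n$,*
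$$\tilde N_{x_n}=N_{x_n}+\sum_{\substack{a\ge1,\ b\ge0\\ n-2\le 2a+b\le n}}\varphi_b\sum_\mu(z_{a,b}:\chi_\mu)\,N_{\mu,s}.$$

Theorem 3.4 gives the corresponding formula for the whole Hecke algebra. Theorem 5.3 evaluates $z_{a,b}$ in closed form in the range needed for the conjecture.

**Theorem B (the billiards conjecture).**

1. *Let $q=1$ and $\operatorname{char}\Bbbk=p\ge3$, and form $\zeta_n$ with parameter $\ell=p$. Then $\tilde N_{x_n}=\zeta_n$ for all $n<2p(p+1)$. Equality fails at $n=2p(p+1)$.*
2. *Let $q\in\mathbb C$ have odd order $\ell\ge3$. Then $\tilde N_{x_n}=\zeta_n$ for all $n$.*

Together with Donkin's formula, part 1 gives $\operatorname{ch}T(\mu)$ explicitly whenever $p^r\le\mu_1,\mu_2<p^{r+2}(p+1)$ for some $r\ge0$. By Schur–Weyl duality [Do], it gives all decomposition numbers of $S_n$ for partitions with at most three rows when $n\le p^3+p^2-2$. Beyond $n=2p(p+1)$, Theorem A remains exact, but we do not obtain a closed form in characteristic $p$.

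The proof uses Rickard complexes [CR] and minimal tilting complexes (see [Gr]). It was suggested by the description of tilting modules through co-t-structures on the nilpotent cone [AH], but does not depend on it.

## 2. Preliminaries

In a Krull–Schmidt category, the minimal form of a complex is obtained by cancelling isomorphisms between summands. We always write $X^d$ for a term of the minimal complex. Hence:

**(2.1)** If $X\to Y\to Z$ is a triangle, then $Z^d$ is a summand of $Y^d\oplus X^{d+1}$. Equality holds if $X^j$ and $Y^j$ have no common summand for $j=d,d+1$.

We use standard facts about induction and translation from [Ja] and, for quantum groups, [APW, An, So]. For strictly dominant $\mu$ we have $J(\mu)=\nabla(\mu)$ and $J(w_0\mu)=\Delta(\mu)[-3]$. If $\lambda_i=0$, then $J(\lambda)=0$. If $\lambda_i>0$, then
$$J(\lambda)=R\mathrm{Ind}_i\nabla_i(\lambda),\qquad J(\sigma_i\lambda)[1]=R\mathrm{Ind}_i\Delta_i(\lambda).\tag{2.2}$$
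Here $\sigma_i$ is the reflection in the simple root $\alpha_i$, and $\mathrm{Ind}_i$ is induction from the minimal parabolic. The modules $\nabla_i(\lambda),\Delta_i(\lambda)$ are those of its Levi factor, of dimension $\lambda_i$.

Let $V$ be the three-dimensional module of highest weight $\varpi_2$. Let $\Lambda^i,S^i,D^i$ be its quantum exterior, symmetric and divided powers, all zero for $i<0$.

**Lemma 2.1.** *Let $a\ge1$ and $b\ge0$, and put $i=a-1$, $j=a+b-2$. Then $H_{a,b}$ is the complex $D^i\otimes S^j\to D^{i-1}\otimes S^{j+1}$ in degrees $0,1$, whose map is comultiplication followed by multiplication.*

*Proof.* By the tensor identity, this map is induced from
$$D^i\otimes\Bbbk_{j\varpi_2}\to D^{i-1}\otimes V\otimes\Bbbk_{j\varpi_2}\to D^{i-1}\otimes\Bbbk_{(j+1)\varpi_2}.$$
That composite is dual to multiplication by a variable in a quantum polynomial ring. So it is surjective, with kernel $\Delta_1(a,b)$. Apply (2.2). ∎

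## 3. Proof of Theorem A

### 3.1 Singular Soergel bimodules

We use Abe's model [Ab1, Ab2], which does not require a faithful realization. Its hypotheses hold because each finite parabolic subgroup permutes a basis of the linear forms in $O$.

The objects are the proper subsets $I$ of $\{s_0,s_1,s_2\}$. The 1-morphisms are generated by induction and restriction between the invariant rings $O^I$, normalized to be self-dual. We compose them like functors, from right to left. The reversed word $X^*$ is adjoint to $X$, up to a shift that depends only on the source and target.

For $X:I\to I'$, let $[X]$ be the normalized class of the Soergel bimodule $O\otimes_{O^I}X\otimes_{O^{I'}}O$, with $[X(1)]=v[X]$. Up to shift, the indecomposables have the bar-invariant classes $\tilde C_w$. The Hom formula gives:

**(3.1)** If $[X]=\sum m_wC_w$ and $[Y]=\sum n_wC_w$ with $m_w,n_w\in\mathbb N$, then $\operatorname{Hom}^{<0}(X,Y)=0$ and $\dim\operatorname{Hom}^0(X,Y)=\sum m_wn_w$.

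Call one-element subsets *edge types* and two-element subsets *vertex types*. Define
$$L:\{s_i\}\to\{s_{i-1},s_i\},\qquad R:\{s_i\}\to\{s_i,s_{i+1}\},\qquad F:\{s_i\}\to\varnothing\to\{s_{i+1}\},$$
and $E=L^*R$. The indices in a word are determined by its source, so we omit them. Every argument has a *mirror*, which exchanges $L\leftrightarrow R$ and $F\leftrightarrow F^*$.

The following isomorphisms of finite type $A_2$, and their mirrors, hold over any field:
$$RR^*\cong 1(2)\oplus1\oplus1(-2),\qquad FR^*\cong L^*(1)\oplus L^*(-1),\qquad FF^*\cong1\oplus L^*L.\tag{3.2}$$

The next result was proved for generic $q$ in [E1]; see also [ET]. At roots of unity it is listed as conjectural in [EH].

**Proposition 3.1 (quantum Satake).** *For each vertex type as source, there is a functor from $\mathcal T$ to 1-morphisms between vertex types. These functors take tensor product to composition, send $V$ to $RL^*$, and are fully faithful onto maps of degree zero.*

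*Proof.* Elias [E1] defines a functor on $\mathfrak{sl}_3$-webs. It sends the generating webs to composites of Frobenius structure maps, which are defined over $\mathbb Z[q^{\pm1}]$. The web relations are identities between maps of free $\mathbb Z[q^{\pm1}]$-modules, so they survive specialization to $\Bbbk$. The additive Karoubi envelope of the web category is $\mathcal T$ [E2]. This gives the functor.

By Lusztig [Lu], the image of $T$ has class $\sum_\mu(\operatorname{ch}T:\chi_\mu)\,C_{\theta(\mu)}$, where $\theta(\mu)$ is the longest element of the corresponding double coset. By (3.1), the Hom spaces on the two sides have equal dimension. It remains to prove faithfulness, for which we use splitting objects as in [Co].

Suppose a nonzero map $X\to Y$ is killed. Then so is the corresponding surjection $f:Y^*\otimes X\to\Bbbk$. Choose a module $Z=\nabla(\lambda)$ that is tilting, with $\lambda$ deep in the dominant chamber; in positive characteristic, take a large Steinberg module. By Kempf vanishing, $Z\otimes\ker f$ has a good filtration. So $Z\otimes f$ splits, and $Z$ is killed. But the image of $Z$ has nonzero class. ∎

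We identify tilting modules with their images. Put
$$P_0=L^*,\qquad P_1=FL^*=F^*R^*,\qquad P_2=R^*,\qquad Q_f=P_{2-f}^*.$$
Then $E=P_0Q_0$, and (3.2) gives
$$\begin{gathered}FP_0=P_1,\qquad FP_1\cong P_2\oplus P_0\Lambda^2,\qquad FP_2\cong P_0(1)\oplus P_0(-1),\\ RP_e\cong\Lambda^{e+1}(-e)\oplus(\text{higher shifts of }\Lambda^{e+1}).\end{gathered}\tag{3.3}$$

By [LP, Theorem 1(ii)], for fixed source and target the classes $[P_e\chi_\mu Q_f]$ are distinct Kazhdan–Lusztig basis elements. As the source varies, they give all $C_w$ for which $w$ has more than one reduced expression.

Let $\mathcal P$ consist of the direct sums of objects $P_eTQ_f(b)$ with $T\in\mathcal T$. By (3.3), its mirror and their adjoints, $\mathcal P$ is stable under $E,F,F^*$ on both sides. By (3.1), a degree zero map
$$P_eTQ_f(b)\to P_{e'}T'Q_{f'}(b')$$
vanishes if $b'<b$, or if $b'=b$ and $(e,f)\ne(e',f')$. If all three indices agree, these maps are exactly $\operatorname{Hom}_U(T,T')$. Indeed, the natural map is injective because the bimodules are free on each side, and the dimensions agree.

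Taking the multiplicity object $T$ therefore defines additive functors $\operatorname{gr}_{e,f,b}:\mathcal P\to\mathcal T$. A complex in $\mathcal P$ is minimal exactly when all its images are minimal. There are similar functors $\operatorname{gr}_{e,b}$ on sums of objects $P_eT(b)$, and $\operatorname{gr}_{f,b}$ on sums of objects $TQ_f(b)$. They turn composition into tensor product, with shifts adding.

### 3.2 Two complexes

Multiplication $O^{s_i}\otimes_{O^{s_i,s_{i+1}}}O^{s_{i+1}}\to O$ is surjective. It defines a complex
$$\Psi=[E(-1)\to F]\quad\text{in degrees }-1,0.$$
The adjoint of its mirror is a complex
$$\Phi=[F\to E(1)]\quad\text{in degrees }0,1.$$
There are triangles $F\to\Psi\xrightarrow{\pi}E(-1)[1]$ and $E(1)[-1]\xrightarrow{\iota}\Phi\to F$.

**Lemma 3.2.**

1. *The complex $\operatorname{gr}_{e,b}(\Psi^iP_0)$ is $D^{i-e}[i-e]$ if $b=e-i$, and is zero otherwise. The map $\Psi^{i+1}P_0\to\Psi^iP_0V(-1)[1]$ given by $\pi$ induces comultiplication, up to a nonzero scalar.*
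2. *The complex $\operatorname{gr}_{f,b}(Q_0\Phi^j)$ is $S^{j-f}[f-j]$ if $b=j-f$, and is zero otherwise. The map $VQ_0\Phi^j(1)[-1]\to Q_0\Phi^{j+1}$ given by $\iota$ induces multiplication, up to a nonzero scalar.*

*Proof.* Part 2 is the adjoint of the mirror of part 1, so we prove part 1. First,
$$\Psi P_0=[P_0V(-1)\to P_1],\qquad\Psi P_1\simeq[P_0\Lambda^2(-2)\to P_2],\qquad\Psi P_2\simeq P_0(-3)[1].\tag{3.4}$$
For the third formula, the differential is a surjection of free modules over the invariant ring of the target, so it splits. For the second, the differential of $\Psi F^*$ is a surjection $L^*L\oplus L^*L(-2)\to L^*L\oplus1$. Its component $L^*L\to L^*L$ must hit the generator of lowest degree, so it is invertible. Cancel it and compose with $R^*$.

Give $P_eT(b)$ the *level* $e-b$. By (3.4), $\Psi$ raises the level by exactly one. This proves the vanishing statement.

By (3.3), $\operatorname{gr}_{e+1,b}(\Psi X)\cong\operatorname{gr}_{e,b}(X)$ naturally in $X$, for $e=0,1$. So it suffices to treat $e=0$.

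Before cancellation, the degree $-r$ term of $\Psi^iP_0$ is the sum of the objects
$$F^{c_0}P_0\,(RF^{c_1}P_0)\cdots(RF^{c_r}P_0)(-r),\qquad c_0+\dots+c_r+r=i.$$
By (3.3), the summands of $F^cP_0$ have level at most $c$. Equality holds only for one summand $P_c$, when $c\le2$. Hence $RF^cP_0$ is $\Lambda^{c+1}(-c)$ plus tilting modules with higher shifts. So $\operatorname{gr}_{0,-i}$ keeps only the terms with $c_0=0$, and sends them to $\Lambda^{c_1+1}\otimes\dots\otimes\Lambda^{c_r+1}$.

The differential is an alternating sum of maps $\Lambda^c\otimes\Lambda^{c'}\to\Lambda^{c+c'}$ on adjacent factors. Each such map is the lowest-shift component of a surjection. Higher shifts cannot map to the lowest shift, so the component is nonzero when $c+c'\le3$. These Hom spaces are one-dimensional, and $d^2=0$ gives associativity.

After rescaling, the complex is therefore the degree $i$ part of the bar complex of the quantum exterior algebra. That algebra is Koszul, so the only cohomology is $D^i\subset V^{\otimes i}$, in degree $-i$. Finally, $\pi$ induces the identity on $V^{\otimes(i+1)}$, and hence the inclusion $D^{i+1}\subset D^i\otimes V$. ∎

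By (3.2), $F$ is invertible modulo maps that factor through $\mathcal P$. So $F^m$ has exactly one indecomposable summand $B_m$ outside $\mathcal P$. Its class is $\tilde C_x$, where $x=s_is_{i+1}\cdots s_{i+m}$.

Let $K_m$ be the cone of the $m$-th power $\Phi^m\to\Psi^m$ of the map $\Phi\to F\to\Psi$.

**Lemma 3.3.** *For $m\ge3$, the minimal complex of $K_m$ has terms in $\mathcal P$, and*
$$[B_m]=[\Phi^m]+\sum_{d\ge0}(-1)^d[K_m^d].$$

*Proof.* Each $\Psi^mP_e$ lies in degrees $\le-1$:

- For $e=0$, its images under $\operatorname{gr}$ are the parts of the bar complex of positive degrees $m,m-1,m-2$.
- For $e=2$, use (3.4).
- For $e=1$, use the triangle $P_1\to\Psi P_0\to P_0V(-1)[1]$.

By adjunction, $\operatorname{Hom}(Y,\Psi^m)=0$ in the homotopy category for every $Y\in\mathcal P$. The minimal complex of $\Psi^m$ ends in degree zero, and the inclusion of any summand of that last term is not null-homotopic. So the last term is exactly $B_m$. By the mirror statement and adjunction, the minimal complex of $\Phi^m$ begins with $B_m$. All other terms of both complexes lie in $\mathcal P$.

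The map $\Phi^m\to\Psi^m$ is an isomorphism modulo $\mathcal P$, so it is invertible on $B_m$. Cancel the two copies of $B_m$ in the cone. The new differential factors through $B_m$, so the result is minimal. Thus $K_m^d=(\Phi^m)^{d+1}$ for $d\ge0$. ∎

### 3.3 The formula

**Theorem 3.4.** *Each $P_eT(\mu)Q_f$ is indecomposable. For $x=s_is_{i+1}\cdots s_{i+m}$,*
$$\tilde C_x=C_x+\sum_{e,f=0}^2\ \sum_{\substack{a\ge1,\ b\ge0\\2a+b=m+2-e-f}}\varphi_b\,[P_e\,z_{a,b}\,Q_f].$$

Up to inversion $w\mapsto w^{-1}$, these two statements cover every $w\neq1$.

*Proof.* The degree zero endomorphism ring of $P_eT(\mu)Q_f$ is $\operatorname{End}T(\mu)$, which is local.

For $m\le2$ we have $[F^m]=C_x$. Lemma 2.1 gives $z_{a,b}=0$ when $2a+b\le4$, so the formula holds. Let $m\ge3$, and factor the map defining $K_m$ as
$$\Phi^m\to F\Phi^{m-1}\to\Psi\Phi^{m-1}\to\Psi F\Phi^{m-2}\to\dots\to\Psi^m.$$
The successive cones alternate between $\Psi^rE(1)\Phi^t$ and $\Psi^rE(-1)\Phi^t[1]$, with $r+t=m-1$.

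Fix $e,f$, and put $i=r-e$ and $j=t-f$. By Lemma 3.2, the $(e,f)$-parts of these two cones lie in the single shifts $j-i+1$ and $j-i-1$ respectively. So for a given $b$, at most two cones contribute to $\operatorname{gr}_{e,f,b}K_m$, and they are consecutive.

By the octahedral axiom, $\operatorname{gr}_{e,f,b}K_m$ is the fibre of $\operatorname{gr}_{e,f,b}$ applied to
$$\Psi^rE(1)\Phi^t\xrightarrow{\ \iota\ }\Psi^r\Phi^{t+1}[1]\xrightarrow{\ \pi\ }\Psi^{r-1}E(-1)\Phi^{t+1}[2],\qquad j-i+1=b.$$
The maps $\iota$ and $\pi$ act on different factors. Applying $\pi$ first, the composite factors, up to sign, through $\Psi^{r-1}P_0\,V\,Q_0\Phi^t[1]$. By Lemma 3.2 it therefore induces a nonzero multiple of
$$D^i\otimes S^j\to D^{i-1}\otimes V\otimes S^j\to D^{i-1}\otimes S^{j+1},$$
shifted by $[i-j]$. At the two ends of the sequence, a missing cone corresponds to a negative power, which is zero. By Lemma 2.1, for $b\ge0$,
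$$\operatorname{gr}_{e,f,b}K_m\cong H_{a,b}[1-b],\qquad 2a+b=m+2-e-f.$$
If there is no such integer $a\ge1$, this complex is zero.

The $(e,f,b)$-part of the sum in Lemma 3.3 is thus
$$\sum_{d\ge0}(-1)^d\operatorname{ch}H_{a,b}^{d+1-b}=(-1)^{b-1}\chi(H_{a,b})+z_{a,b},$$
where $\chi$ is the Euler characteristic. Neither $\chi(H_{a,b})$ nor $[\Phi^m]$ depends on $(\Bbbk,q)$. For $(\Bbbk,q)=(\mathbb C,1)$ we have $[B_m]=C_x$, and $z_{a,b}=0$ by Bott's theorem.

Subtract that case. We find that $\tilde C_x-C_x$ is a combination of the elements $[P_e\chi_\mu Q_f]$, with the stated coefficients of $v^b$ for $b\ge0$. Bar invariance gives the coefficients for $b<0$. ∎

*Proof of Theorem A.* Take source $\{s_0\}$ and $m=n-1$. The terms with $f=0,2$ have a finite simple reflection as a left descent, so they vanish in the antispherical module. For $f=1$ we get $2a+b=n-e$.

It remains to identify the alcoves. The class of $Q_1$ is the basis element of the fundamental alcove translated by $\rho$. The 1-morphism $V$ moves vertices by the weights of $V$. Hence the top alcove of $[P_e\chi_\mu Q_1]$ lies in $\mu+[0,1]^2$. It has $s$ as a right descent, so this class maps to $N_{\mu,s}$. ∎

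## 4. Wavefronts

Orient the edges of the triangular lattice in the directions
$$e_1=(1,0),\qquad e_2=(-1,1),\qquad e_3=(0,-1).$$
An edge is *dominant* if its interior lies in the open dominant chamber. For a vertex $u$, let $\mathrm{in}(u)$ and $\mathrm{out}(u)$ be the sums of the dominant edges entering and leaving $u$. At $(j,0)$ with $j>0$, one edge enters along $e_3$ and one leaves along $e_2$. At $(0,j)$, one enters along $e_2$ and one leaves along $e_1$.

Let $G\varepsilon$ be the sum of the dominant edges that leave the head of $\varepsilon$ in a direction different from that of $\varepsilon$. Define
$$\varepsilon_{2j}:(j,1)\to(j,0),\qquad\varepsilon_{2j-1}:(j,0)\to(j-1,1),\qquad\varepsilon_{-1}=0.$$
Let $\varepsilon_n'$ be the segment obtained from $\varepsilon_n$ by swapping coordinates. *Diagonal $\delta$* is the line $u_1-u_2=\delta$.

For $k\ge1$ and $g\ge0$, the *wavefront* $\omega_{k,g}$ is the sum of the dominant edges in the box $[0,k]\times[0,\lfloor g/2\rfloor+1]$ whose tail (for $g$ even) or head (for $g$ odd) lies on diagonal $k-\lceil g/2\rceil$. Thus $\omega_{k,0}=\varepsilon_{2k-1}$. Put $\omega_{k,g}=0$ for $k\le0$.

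Define sets of strictly dominant vertices:

- $\Sigma_{k,2h}$ consists of those on diagonal $k-h+1$ with $u_1\le k$.
- $\Sigma_{k,2h+1}$ consists of those on diagonal $k-h-1$ with $u_1<k$.

**Lemma 4.1.** *Let $k\ge1$.*

1. *The set $\Sigma_{k,g}$ consists of the vertices at which at least two edges of $\omega_{k,g}$ end, and*
$$G\omega_{k,g}=\omega_{k,g+1}+\sum_{u\in\Sigma_{k,g}}\mathrm{out}(u).$$
2. *For $u\in\Sigma_{k,g}$, the $e_3$-edge leaving $u$ does not occur in $\omega_{k-1,g+2}$.*
3. *With $\delta=k-h-1$,*
$$\omega_{k,2h+1}+\omega_{k-1,2h+2}=\sum_{\substack{u_1-u_2=\delta\\u_1<k}}\mathrm{in}(u)+\sum_{\substack{u_1-u_2=\delta-1\\u_1<k}}\mathrm{out}(u).$$

*Proof.* Put $\delta=k-h-1$. The directions $e_1,e_3$ raise the diagonal by one, and $e_2$ lowers it by two. For a strictly dominant vertex of the box, the definitions give the following table.

| $g$ | vertex | entering, in $\omega_{k,g}$ | leaving, in $\omega_{k,g+1}$ |
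|---|---|---|---|
| $2h$ | diagonal $\delta+2$ | $e_1,e_3$ | $e_2$ |
| $2h$ | diagonal $\delta-1$ | $e_2$ | $e_1,e_3$ |
| $2h+1$ | diagonal $\delta$, $u_1<k$ | all three | all three |
| $2h+1$ | $(k,h+1)$ | $e_1$ | $e_2,e_3$ |

At a boundary vertex the same table holds after deleting the non-dominant edges. The single outgoing edge is then present exactly when the single incoming edge is. This proves part 1.

For part 2, the $e_3$-edges of $\omega_{k-1,g+2}$ start on diagonal $k-h-2$ if $g=2h$, and on diagonal $k-h-4$ if $g=2h+1$. Neither is the diagonal of $\Sigma_{k,g}$.

For part 3, the only incomplete stars on the left side are at $(k,h+1)$ and $(k-1,h+1)$. The single edge entering the first is the missing edge leaving the second. ∎

Part 1 says that $\omega_{k,g+1}$ arises from $G\omega_{k,g}$ by Jensen's *merge rule*: wherever the edges leaving a vertex are superposed, keep only the superposed ones, once each.

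## 5. Computing $z_{a,b}$

We treat two cases together:

- **(M)** $q=1$ and $\operatorname{char}\Bbbk=p\ge3$. Put $\ell=p$.
- **(Q)** $q\in\mathbb C$ has odd order $\ell\ge3$. Put $p=\infty$.

We draw the $\ell$-alcoves at scale $1/\ell$. By the translation principle, we may label modules and the complexes $J$ by facets, and write characters as sums of dominant facets.

Let $\Theta$ be translation from a block of edges to the regular block. On characters, it sends an edge to the sum of the two adjacent alcoves. Following $\Theta$ by translation to the next type of edge gives a functor $G$, which acts on characters as in Section 4. Let $\mathrm{In}(u)$ and $\mathrm{Out}(u)$ be the translates of $\nabla(u)$ with characters $\mathrm{in}(u)$ and $\mathrm{out}(u)$.

Call an alcove *even* if it is a translate of the fundamental alcove, and *odd* otherwise. An edge has the parity of the alcove above it, so the odd edges are those in direction $e_2$. An indecomposable tilting module has the parity of its label.

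We use four standard facts.

**(T1)** Translation to a facet in the closure sends $J$ to $J$. If $C^-$ and $C^+$ are the alcoves below and above an edge $\varepsilon$, there is a triangle $J(C^-)\to\Theta J(\varepsilon)\to J(C^+)$. For dominant $\varepsilon$ we have $\Theta T(\varepsilon)=T(C^+)$, so $\Theta$ preserves minimal complexes.

**(T2)** The functor $\mathrm{St}\otimes(-)^{[1]}$ identifies $\operatorname{Rep}SL_3(\Bbbk)$ with the sum of the vertex blocks, preserving tilting modules. In particular, the part with $u_1+u_2\le p$ is semisimple. For such $u$, the socle of $\mathrm{Out}(u)$ is simple, labelled by the $e_3$-edge leaving $u$.

**(T3)** If $0<\lambda_i\le\ell$, or $\lambda_i=\ell A$ with $1\le A\le p$, then $\Delta_i(\lambda)$ is simple. Hence $J(\sigma_i\lambda)[1]\cong J(\lambda)$.

**(T4)** For $j\le p$, the module $T(\varepsilon_{2j})$ has character $\varepsilon_{2j}+\varepsilon_{2j-3}$, and likewise with primes. We have $GT(\varepsilon_{2j})=T(\varepsilon_{2j-1})$, and $GT(\varepsilon'_{2j})=T(\varepsilon'_{2j+1})$ for $j<p$. For strictly dominant $u$ with $u_1+u_2\le p$, the modules $\mathrm{In}(u)$, $\mathrm{Out}(u)$ and $G\,\mathrm{Out}(u)$ are indecomposable tilting modules. The first two are even and the third is odd.

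In case (Q), (T4) is Soergel's formula [So]. In case (M), it says that these small modules have their quantum characters; see [Do, JG, Pa] and the remark after the next lemma.

**Lemma 5.1.** *The complex $J(\lambda)$ lies in degrees $\ge3-\nu(\lambda)$, where*
$$\nu(\lambda)=\sum_{\alpha>0}\max\bigl(0,\lceil\langle\lambda,\alpha^\vee\rangle/\ell\rceil\bigr).$$

*Proof.* For the negative of the fundamental alcove, $J$ is a tilting module in degree $3$. Follow a minimal gallery from there to the alcove containing $\lambda$ in its upper closure. It has $\nu(\lambda)$ upward crossings. By (T1), an upward crossing lowers the bound by at most one, and a downward crossing does not lower it. Finally translate to $\lambda$. ∎

*Remark.* In case (M), (T3) and Lemma 5.1 give $z_{a,b}=0$ for $2a+b\le2p$. So (T4) also follows, for every $p\ge3$, from Theorem 3.4 and the tilting character formula [RW].

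**Proposition 5.2.** *Let $1\le A\le p$. All summands of $\nabla(\varepsilon_{2A})^{-d}$ have parity $d$. For $d\ge1$,*
$$z_d(\nabla(\varepsilon_{2A}))=\omega_{A-d,d-1}.$$

*Proof.* Throughout, $k\ge1$ and $k+g<p$. Then all vertices that occur satisfy $u_1+u_2\le p$.

*Claim: $\tau_{k,g}=\omega_{k,g}+\omega_{k-1,g+1}$ is the character of a tilting module $T_{k,g}$ whose summands have parity $g+1$.*

For $g=0$, take $T(\varepsilon_{2k-1})$. For odd $g$, use Lemma 4.1(3). The strictly dominant vertices contribute modules $\mathrm{In}(u)$ and $\mathrm{Out}(u)$. The boundary vertices together contribute $T(\varepsilon_{2\delta})$ if $\delta\ge1$, and $T(\varepsilon'_{2-2\delta})$ otherwise.

For even $g\ge2$ we have $\Sigma_{k,g-1}=\Sigma_{k-1,g}$. So Lemma 4.1(1) gives
$$\tau_{k,g}=G\tau_{k,g-1}-2\sum_{u\in\Sigma_{k,g-1}}\mathrm{out}(u).$$
Since $G\,\mathrm{in}(u)=2\,\mathrm{out}(u)$, the subtraction removes exactly the images of the summands $\mathrm{In}(u)$. The other images are odd by (T4). This proves the claim.

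Put $M_{0,g}=0$, and write $\mathrm{Out}(\Sigma)=\bigoplus_{u\in\Sigma}\mathrm{Out}(u)$. By induction on $k$, and then on $g$, we construct modules $M_{k,g}$ with good filtration and character $\omega_{k,g}$, such that
$$0\to M_{k-1,g+1}\to T_{k,g}\to M_{k,g}\to0\ \text{ is exact},\qquad GM_{k,g-1}\cong M_{k,g}\oplus\mathrm{Out}(\Sigma_{k,g-1})\ \text{ if }g\ge1.\tag{5.1}$$

For $g=0$, put $M_{k,0}=\nabla(\varepsilon_{2k-1})$ and apply $G$ to
$$0\to\nabla(\varepsilon_{2k-3})\to T(\varepsilon_{2k})\to\nabla(\varepsilon_{2k})\to0.\tag{5.2}$$

To pass from $g$ to $g+1$, apply $G$ to the sequence in (5.1). Any submodule $\mathrm{Out}(u)$ of a quotient of $GT_{k,g}$ splits off. Indeed, by adjunction the extension class lies in an $\operatorname{Ext}^1$ group of the semisimple category in (T2). After splitting off $\mathrm{Out}(\Sigma_{k-1,g+1})$ we get
$$0\to M_{k-1,g+2}\to T'\to GM_{k,g}\to0,$$
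with $T'$ tilting. Comparing characters, $T'\cong T_{k,g+1}\oplus\mathrm{Out}(\Sigma_{k,g})$.

The socle of $M_{k-1,g+2}$ involves only labels in $\omega_{k-1,g+2}$. By (T2) and Lemma 4.1(2), this submodule meets $\mathrm{Out}(\Sigma_{k,g})$ trivially. So $\mathrm{Out}(\Sigma_{k,g})$ embeds in $GM_{k,g}$ and splits off. The quotient is the required $M_{k,g+1}$.

Splicing (5.2) for $k=A$ with the sequences (5.1) gives a tilting resolution of $\nabla(\varepsilon_{2A})$. For $d\ge1$, its degree $-d$ term is $T_{A-d,d-1}$ and its $d$-th syzygy is $M_{A-d,d-1}$. Consecutive terms have opposite parity, so the resolution is minimal. ∎

For $b\ge-1$ not divisible by $\ell$, put $B=\lfloor b/\ell\rfloor$ and
$$w(A,b)=\omega_{A+B-b,\ b-2B-1}.$$

**Theorem 5.3.** *Let $a=\ell A+r\ge1$ and $b=\ell B+t\ge0$, with $0\le r,t<\ell$ and $A\le p$. Then $z_{a,b}$ is given by the table. Each facet in the last column stands for $\chi_\mu$, where $\mu$ is its point linked to $(a,b)$.*

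| facet of $(a,b)$ | condition | $z_{a,b}$ |
|---|---|---|
| $\mathrm I(A,B)$ | $r=0<t$ | $w(A,b)$ |
| $\mathrm{II}(A,B)$ | $r+t=\ell$ | $0$ |
| $\mathrm{III}(A,B)$ | $t=0<r$ | $w(A,b-1)$ |
| $\mathrm{Lo}(A,B)$ | $r,t>0$, $r+t<\ell$ | $\Theta\sum_{A'\le A}w(A',b)$ |
| $\mathrm{Up}(A,B)$ | $r+t>\ell$ | $\Theta\sum_{A'\le A}w(A',b-1)$ |
| vertex | $r=t=0$ | $0$ |

*Proof.* We denote the complex $H_{a,b}$ by the name of the facet of $(a,b)$.

**Step 1: $\mathrm{II}(A,B)$ lies in degrees $\ge-2B$.** Since $b>2B$, this will give the entry for type II.

The complex is $J(\lambda)[1]$, where $\lambda=(-a,\ell c)$ and $c=A+B+1$. The Levi module $\nabla_2(\lambda)$ is a Steinberg module tensored with the Frobenius twist of a $c$-dimensional dual Weyl module. By the rank one version of Lemma 5.1, its minimal tilting resolution has length at most $(c-1)/p$.

The Weyl factors in degree $-\kappa$ are $\Delta_2(\lambda-i\ell\alpha_2)$ with $0\le2i\le A+B$, and $i\ge1$ if $\kappa\ge1$. By (2.2), such a factor contributes $J(\eta)[2+\kappa]$, where $\eta=(b-i\ell,-\ell(c-2i))$. We have
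$$\nu(\eta)=\max(0,B+1-i)+\max(0,i-A)\le B+1,$$
and the contribution lies in degrees $\ge1-\nu(\eta)-\kappa$. If $B\ge1$, then $\kappa\le B$, and the bound follows. If $B=0$, then $\kappa\le1$, and $\kappa=1$ forces $\nu(\eta)=0$.

**Step 2: crossing an edge of type II.** By (T1) there is a triangle
$$\mathrm{Lo}(A,B)\to\Theta\,\mathrm{II}(A,B)\to\mathrm{Up}(A,B).$$
Translating it to the other two types of edge gives two more triangles. The three pairs $(X,Z)$ of outer terms are
$$(\mathrm{Lo}(A,B),\mathrm{Up}(A,B)),\qquad(\mathrm I(A,B),\mathrm{III}(A,B+1)),\qquad(\mathrm{III}(A,B),\mathrm I(A+1,B)).$$
By Step 1 and (2.1):

**(5.3)** For each pair, $Z^{-d-1}$ is a summand of $X^{-d}$ when $d\ge2B$, with equality when $d>2B$.

**Step 3: type I.** We have $\mathrm I(0,B)=0$. By (T3), $\mathrm I(A,0)=\nabla(\varepsilon_{2A})$ for $A\ge1$. For $A,B\ge1$, apply (5.3) twice. It shows that $\mathrm I(A,B)^{-d}$ is a summand of $\mathrm I(A-1,B-1)^{-d+2}$ for $d\ge2B+1$, with equality for $d\ge2B+2$. Since $\ell\ge3$, Proposition 5.2 and induction on $B$ give:

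**(5.4)** The summands of $\mathrm I(A,B)^{-d}$ have parity $d$ for $d\ge\ell B$. For $d>\ell B$, we have $z_d(\mathrm I(A,B))=\omega_{A+B-d,\,d-2B-1}$.

Taking $d=b$ gives the entry for type I.

**Step 4: type III.** For $B\ge1$, (5.3) gives $z_b(\mathrm{III}(A,B))=z_{b-1}(\mathrm I(A,B-1))$, as required.

For $B=0$ we must show that $z_0=\omega_{A,0}=\varepsilon_{2A-1}$. If $A=0$, the complex vanishes by (T3). Let $A\ge1$. By (T3) and Serre duality,
$$\mathrm I(A,-1)=\nabla(\varepsilon_{2A-1})[-1],\qquad\mathrm{II}(A,-1)=\Delta(\varepsilon_{2A})[-1].$$
The second triangle of Step 2, with $B=-1$, shows that $\mathrm{III}(A,0)$ is the fibre of a map $f:\nabla(\varepsilon_{2A-1})\to\Delta(\varepsilon_{2A-1})$.

This map is not an isomorphism. For $A\ge2$, its source is not tilting. For $A=1$, the complex $H_{\ell+1,0}$ has nonzero cohomology in degree zero, because $\Delta_1(\ell+1,0)$ contains $\nabla_1(\ell-1,1)$.

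So $f$ kills the highest weight space. The minimal complexes of its source and target overlap only in degree zero, where both are $T(\varepsilon_{2A-1})$. Hence nothing cancels, and $z_0=\varepsilon_{2A-1}$.

**Step 5: alcoves.** Fix $B$ and omit it. We show by induction on $A$ that the summands of $\mathrm{Lo}(A)^{-d}$ have parity $d$ for $d\ge\ell B$, and that
$$\mathrm{Lo}(A)^{-d}\cong\bigoplus_{A'\le A}\Theta\,\mathrm I(A')^{-d}\qquad(d>\ell B).$$

For $A=0$ the complex is $\nabla(a,b)$, by (T3). It lies in degrees $\ge-2B$ by Lemma 5.1, and is an even tilting module if $B=0$. So both assertions hold.

For $A\ge1$, (T1) gives a triangle
$$\mathrm{Lo}(A)\to\Theta\,\mathrm I(A)\to\mathrm{Up}(A-1).$$
The terms appear in this order because the first coordinate of the inducing weight is $-a$. So $\mathrm{Lo}(A)^{-d}$ is a summand of $\Theta\,\mathrm I(A)^{-d}\oplus\mathrm{Up}(A-1)^{-d-1}$. For $d\ge\ell B$, this has parity $d$ by (5.3), (5.4) and induction.

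For $d>\ell B$, the modules $\Theta\,\mathrm I(A)^{-d}$ and $\mathrm{Up}(A-1)^{-d}$ have opposite parity. So nothing cancels in these degrees. Also $\mathrm{Up}(A-1)^{-d-1}\cong\mathrm{Lo}(A-1)^{-d}$ by (5.3). This completes the induction and gives the entry for Lo. The entry for Up follows from (5.3), since there $t\ge2$.

**Step 6: vertices.** By (T3), $H_{a,b}=J(a,b)$. This is zero if $B=0$, and is $\mathrm{St}\otimes\nabla(A,B)^{[1]}$ otherwise. In case (Q) it is tilting. In case (M) it lies in degrees $\ge1-2B>-b$, by Lemma 5.1 applied to $(A,B)$. So $z_{a,b}=0$. ∎

## 6. Proof of Theorem B

We paraphrase the rules of [LW, §4], with the correction of [JT, §3.1]. Weights are now unscaled.

A labelled point is a pair $(\mu,n(v^b))$. A *small step* moves one unit forward and adds $2$ to $n$. A *rest* stays in place, and adds $3$ to $n$ and $1$ to $b$. For each $k\ge1$, start at $(k\ell,0)$ with label $2k\ell(v^0)$. Move along the dominant edges of the $\ell$-alcoves as follows.

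1. Take $\ell-1$ small steps and then rest. The last point is a *seed*.
2. A seed at distance one from the tail of its edge rests, takes $\ell-2$ small steps, and rests again. The last point is a seed.
3. Any other seed takes a *giant leap*. It travels $\ell-1$ units, turning at the head of its edge into each dominant edge of a different direction. This adds $2\ell+1$ to $n$ and $1$ to $b$. After the merge rule is applied, the endpoints are seeds.
4. Each seed that leaps also sends a ball into each adjacent alcove, along the direction $e_i$ pointing into that alcove. The ball takes small steps. When the next step would land on a wall, the ball instead stays in place and its direction is reflected in that wall. Such a bounce adds $3$ to $n$. Successive bounces change $b$ by $+1,-1,+1,\dots$.

Let $\tilde Z$ be the multiset of all points produced, excluding the starting points. Then $\zeta_0=N_{x_0}$, and for $n\ge1$,
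$$\zeta_n=N_{x_n}+\sum_{\substack{(\mu,n'(v^b))\in\tilde Z\\n-2\le n'\le n}}\varphi_b\,N_{\mu,s}.$$

Call $(a,b)=((n-b)/2,\,b)$ the *index* of the label $n(v^b)$.

**Proposition 6.1.** *The sum of $\chi_\mu$ over the points of $\tilde Z$ with index $(a,b)$ is the entry of the table in Theorem 5.3.*

*Proof.* Give a vertex $\ell u$ the class $u_1-u_2\in\mathbb Z/3$. Two points on edges are linked exactly when their tails have the same class and they lie at the same distance from their tails. The tails of $\omega_{k,g}$ have class $k+g$.

*Points on edges.* Fix $k$. The initial small steps have index $(\ell k+r,0)$, and lie on $\varepsilon_{2k-1}$ at distance $r$. This is the entry for type III with $b=0$.

Let $b=\ell B+t$ with $0<t<\ell$, and put $A=k+b-B$. We claim that the seeds with exponent $b$ have index $(\ell A,b)$. We also claim that there is exactly one on each edge of $\omega_{k,b-2B-1}$, at distance $\ell-t$ from its tail.

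This holds for $b=1$ by rule 1. If $t\le\ell-2$, a giant leap adds $(\ell,1)$ to the index and lowers the distance by one. By Lemma 4.1(1), it advances the wavefront by one. If $t=\ell-1$, rule 2 keeps the same edges. It produces the indices $(\ell A+r,b+1)$ at distance $r$, for $0<r<\ell$. It then produces the seeds of index $(\ell(A+1),b+2)$ at distance $\ell-1$. The claim follows by induction.

The tails of these edges have class $A-B-1$. This is also the class of the tail $(A,B+1)$ of the edge containing the index. So all these points are linked to their indices. Since $k=A+B-b$, we obtain the entries for types I and III.

*Points in alcoves.* Take a seed of index $(\ell A',b)$ with $t\le\ell-2$, and an adjacent alcove $C$. When the ball has index $\lambda$, let $y$ be the element of the affine Weyl group carrying the alcove of $\lambda$ to $C$. We claim that the ball is at $y\lambda$, and moves along the image of $e_1$ under $y$.

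This holds after the first step, because the seed is linked to its index. Small steps preserve it. In an alcove Lo, a bounce adds $(1,1)$ to the index, which reflects the index in the wall of type II. In an alcove Up, a bounce adds $(2,-1)$, which reflects it in the wall of type I. So bounces preserve the claim as well.

For each $A\ge A'$, the index therefore visits once each point of $\mathrm{Lo}(A,B)$ with second coordinate $b$. It also visits once each point of $\mathrm{Up}(A,B)$ with second coordinate $b+1$. Summing over seeds gives the entries for Lo and Up. No other indices occur. ∎

For example, let $\ell=5$ and $(a,b)=(40,8)$. The table gives $\omega_{1,5}=\chi_{(3,7)}+\chi_{(2,15)}$, with label $88(v^8)$. The original rules of [LW] give $(3,7)$ multiplicity two, and Jensen's correction gives multiplicity one.

Theorem A, Theorem 5.3 and Proposition 6.1 now prove part 2 of Theorem B. In case (M), if $2a+b<2p(p+1)$ then $A\le p$. So the same three results give $\tilde N_{x_n}=\zeta_n$ for $n<2p(p+1)$.

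For $n=2p(p+1)$, the only index not covered by Theorem 5.3 is $(p(p+1),0)$. This is a vertex, so it contributes nothing to $\zeta_n$. However, $H_{p(p+1),0}\cong\mathrm{St}\otimes H_{p+1,0}^{[1]}$ by [Ja, II.3.19], and $z_{p+1,0}=\chi_{(p-1,1)}$. Therefore
$$\tilde N_{x_n}-\zeta_n=N_{(p^2-p,\,p),\,s}\ne0.$$
This completes the proof of Theorem B. ∎
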